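\documentclass{amsart}
\usepackage{amssymb}
\usepackage{url,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Progressions with a Fixed Starting Point]{On the Discrepancy of Arithmetic Progressions with a Fixed Starting Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a $\pm1$ sequence has bounded partial sums along each arithmetic progression. We show that for every starting point $a$, the sums along $a+d,a+2d,\ldots$ exceed $d^{c/\log\log d}$ for infinitely many $d$, where $c>0$ is an absolute constant. For an arbitrary $\pm1$ sequence the same holds for almost every $a$, and for the discrepancy of a set relative to an irrational density it holds for every $a$. A matching upper bound would imply the Kakeya conjecture for Minkowski dimension. The proof places many progressions with prime differences inside a small arithmetic Kakeya set.
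\end{abstract}

\maketitle

\section{Introduction}

The following question of Erd\H{o}s goes back to his work with Cantor, Schreiber and Straus in the 1960s.

\begin{problem}[\cite{Erdos66,EG}]\label{prob}
How slowly can a function $h$ grow, if some $f:\N\to\{-1,+1\}$ is to satisfy
\[
\Big|\sum_{k=1}^n f(a+kd)\Big|\le h(d)
\]
for all $a\ge0$ and all $d,n\ge1$?
\end{problem}

For a real sequence $f$, define the \emph{discrepancy} of the progression with starting point $a$ and difference $d$ by
\[
\Delta_f(a,d)=\sup_{n\ge1}\Big|\sum_{k=1}^n f(a+kd)\Big|\in[0,\infty].
\]
Cantor, Erd\H{o}s, Schreiber and Straus found a $\pm1$ sequence for which all these numbers are finite, and Beck~\cite{Beck} proved that $h$ can be taken to be a polynomial. Roth's method~\cite{Roth} shows that $h(d)=o(\sqrt d)$ is impossible.

Roth averages over all residue classes, so the starting point of the unbalanced progression that he finds changes with $d$. We ask how fast the discrepancy must grow when the starting point is held fixed. For $a=0$, even the unboundedness of $\Delta_f(0,d)$ is the Erd\H{o}s discrepancy problem, solved by Tao~\cite{TaoEDP}, who also notes that $\Delta_f(0,d)$ can be finite for each $d$. Shifting $f$ extends Tao's theorem to every $a$. McNamara~\cite{McNamara} made the theorem quantitative, with a rate that is a power of an iterated logarithm. We know of no faster rate in the literature for a fixed starting point, even for the sequences in Problem~\ref{prob}.

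Our main theorem gives a rate that exceeds every power of $\log d$, and indeed $\exp((\log d)^{1-\eps})$ for every $\eps>0$. Throughout, $c=10^{-4}$.

\begin{theorem}\label{thm:main}
Let $f:\N\to\{-1,+1\}$, and consider the inequality
\begin{equation}\label{eq:main}
\Delta_f(a,d)>d^{\,c/\log\log d}.
\end{equation}
\begin{enumerate}
\item If $\Delta_f(b,d)$ is finite for all $b$ and $d$, then for every $a\ge0$ there are infinitely many primes $d$ satisfying \eqref{eq:main}.
\item Without any assumption on $f$, for all $a$ outside a set of density zero there are infinitely many $d$ satisfying \eqref{eq:main}.
\end{enumerate}
\end{theorem}

A $\pm1$ sequence compares a set with the density $1/2$. When the density is irrational, neither an assumption nor an exceptional set is needed.

\begin{theorem}\label{thm:irr}
Let $A\subseteq\N$, let $\alpha\in(0,1)$ be irrational, and put $f=\mathbf 1_A-\alpha$. For every $a\ge0$ there are infinitely many primes $d$ satisfying \eqref{eq:main}.
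\end{theorem}

These theorems fall short of determining the growth rate, since we have no matching upper bound. Our last result shows what such a bound would entail. Consider the following statement.
\begin{quote}
(B) For all $\rho,\eps>0$ and all large $N$, a set of integers that contains a progression with at least $N^\rho$ terms and difference $d$, for each $1\le d\le N$, has at least $N^{1-\eps}$ elements.
\end{quote}
This is a weak form of the arithmetic Kakeya conjecture. Bourgain showed that it implies that Besicovitch sets in $\mathbb R^n$ have full upper Minkowski dimension for every $n$; see the introduction of~\cite{GR}.

\begin{theorem}\label{thm:kakeya}
If \textup{(B)} is false, then Theorems~\ref{thm:main} and~\ref{thm:irr} hold with $d^{c'}$ on the right of \eqref{eq:main}, for some absolute $c'>0$. In particular, \textup{(B)} follows from the existence of a $\pm1$ sequence with $\Delta_f(a,d)\le d^{o(1)}$ for each fixed $a$.
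\end{theorem}

With a fixed starting point we control one residue class modulo each prime, whereas Roth's argument needs all of them. Tao's entropy decrement argument~\cite{TaoChowla} and the expansion theorem of Helfgott and Radziwi\l\l~\cite{HR} pass from one class to all classes near typical integers. We work near very untypical integers, where many progressions with prime differences crowd into a small set. The small set comes from the quadratic residue construction of Green and Ruzsa~\cite{GR}, which gains a constant factor from each prime dividing a squarefree modulus. Positioning progressions by the Chinese remainder theorem is an idea of Erd\H{o}s and Selfridge, developed in~\cite{Ruzsa,GR}. We show that small discrepancy forces $f$ to be nearly periodic on part of this set, and derive a contradiction from that.

\section{Preliminaries}

We write $\T=\mathbb R/\Z$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to the nearest integer. The symbol $\E$ denotes a uniform average, and $p,p'$ always denote primes. For $u\in\ell^2(\Z)$ we put $\hat u(\theta)=\sum_n u(n)e(-n\theta)$. For large $x$ there are at least $x/(2\log x)$ primes in $(x,2x]$.

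From now on $f=\mathbf 1_A-\alpha$ with $A\subseteq\N$ and $0<\alpha<1$, and $\Delta=\Delta_f$. A $\pm1$ sequence is twice such a function, with $\alpha=1/2$. A \emph{segment} of $(a,d)$ is a finite set, possibly empty, of consecutive terms of $a+d,a+2d,\ldots$. The sum of $f$ over a segment has absolute value at most $2\Delta(a,d)$.

We use Vinogradov's estimate in the following form. It follows from \cite[Chapter 25]{Davenport} by discarding prime powers and summing by parts.

\begin{theorem}[Vinogradov]\label{thm:vin}
If $(b,q)=1$ and $|\theta-b/q|\le q^{-2}$, then for $x\ge2$ and every interval $J\subseteq[1,x]$,
\[
\sum_{p\in J}e(p\theta)=O\big((xq^{-1/2}+x^{4/5}+x^{1/2}q^{1/2})(\log x)^4\big).
\]
\end{theorem}

\begin{lemma}\label{lem:vin}
Let $x$ be large and $(\log x)^{10}\le V\le x^{1/6}$. If $|\sum_{p\in J}e(p\theta)|\ge x/V$ for an interval $J\subseteq[1,x]$, then $\|q\theta\|\le V^3/x$ for some positive integer $q\le V^3$.
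\end{lemma}

\begin{proof}
Dirichlet's theorem gives a reduced fraction $b/q$ with $q\le x/V^3$ and $|q\theta-b|\le V^3/x$. If $q>V^3$, Theorem~\ref{thm:vin} bounds the sum by
\[
O\big((xV^{-3/2}+x^{4/5})(\log x)^4\big)=o(x/V).\qedhere
\]
\end{proof}

We also record an elementary inequality. Suppose that $t$ ranges over a finite set of integers and $|\E_t\,e(jt\theta)|\le1/(2H)$ for $1\le j<H$. Expanding the square gives, for all complex $z_1,\ldots,z_H$,
\begin{equation}\label{eq:gram}
\E_t\Big|\sum_{k=1}^H z_ke(kt\theta)\Big|^2
\ge\sum_k|z_k|^2-\frac1{2H}\Big(\sum_k|z_k|\Big)^2
\ge\frac12\sum_k|z_k|^2 .
\end{equation}

\section{Proof of the Main Theorems}

For positive integers $M,H$, call $\cK\subseteq\Z$ an \emph{$(M,H)$-Kakeya set} if $|\cK|\le M/H^4$ and, for each integer $M\le d<2M$, there is an integer $b_d$ with
\[
b_d+kd\in\cK\qquad(1\le k\le H).
\]
Since $H\le|\cK|$, this forces $H\le M^{1/5}$.

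To treat the three theorems together, let $\psi(x)$ be either $\log x/\log\log x$ or $\log x$. For large $x$, both are increasing and at most $\log x$. Both satisfy $\log\log x=o(\psi(x))$, and $\psi(Cx^B)=(B+o(1))\psi(x)$ for fixed $B,C>0$. For $0<\gamma\le1$, call $(\psi,\gamma)$ \emph{admissible} if $(M,H)$-Kakeya sets with $H\ge\exp(\gamma\psi(M))$ exist for infinitely many $M$. For an admissible pair we put
\[
\kappa(x)=\exp(\gamma\psi(x)/500).
\]
The next lemma is the construction of Green and Ruzsa~\cite{GR}, with the parameters that we need. It gives $\kappa(d)=d^{c/\log\log d}$.

\begin{lemma}\label{lem:kakeya}
The pair $(\log x/\log\log x,\,1/20)$ is admissible.
\end{lemma}

\begin{proof}
Let $M$ be the product of the first $r$ odd primes, and let $H=\lfloor(3/2)^{r/7}\rfloor$. The prime number theorem gives $r=(1+o(1))\psi(M)$. As $\frac17\log\frac32>\frac1{20}$, we have $H\ge\exp(\psi(M)/20)$ for large $r$.

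Let $b_d\in[0,M)$ be the residue of $d^2$ modulo $M$, and let $\cK$ consist of all $b_d+kd$ with $M\le d<2M$ and $1\le k\le H$. Fix $k$. Since $4(d^2+kd)=(2d+k)^2-k^2$, the numbers $b_d+kd$ occupy at most $(p+1)/2\le2p/3$ classes modulo each $p\mid M$. They therefore occupy at most $(2/3)^rM$ classes modulo $M$, and they lie in $[0,3HM)$. Summing over $k$, for large $r$ we get
\[
|\cK|\le3H^2(2/3)^rM\le3M/H^5\le M/H^4.\qedhere
\]
\end{proof}

Call $f$ \emph{nearly periodic} along a sequence of intervals $I_j\subseteq\N$ if their lengths and left endpoints tend to infinity, and for every $\delta>0$ there is an $m\in\N$ such that
\begin{equation}\label{eq:np}
\limsup_{j\to\infty}\frac{|\{n\in I_j:f(n+km)\ne f(n)\}|}{|I_j|}\le\delta
\qquad\text{for every }k\in\N.
\end{equation}

\begin{lemma}\label{lem:key}
Let $(\psi,\gamma)$ be admissible. If for some $a\ge0$ we have $\Delta(a,p)\le\kappa(p)$ for all large primes $p$, then $f$ is nearly periodic along some sequence of intervals.
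\end{lemma}

Lemma~\ref{lem:key} is proved in Section~\ref{sec:key}. Here we give two obstructions to near periodicity and deduce the theorems. The first uses a second moment bound of Tur\'an--Kubilius type.

\begin{lemma}\label{lem:G}
Let $G$ be the set of $b\ge0$ such that $\Delta(b,d)<\infty$ for all large $d$. If $f$ is nearly periodic along some sequence of intervals, then $G$ has density zero.
\end{lemma}

\begin{proof}
Suppose that $G$ has upper density $\beta>0$. Put $v=\min(\alpha,1-\alpha)$ and $\delta=\beta v^2/17$, and take $m$ as in \eqref{eq:np}. There are $s\ge\beta m$ elements $b_1,\ldots,b_s$ of $G$ that are distinct modulo $m$. Choose a finite set $\cP$ of primes such that $\sigma=\sum_{p\in\cP}1/p\ge1$ and $\Delta(b_i,mp)<\infty$ for all $i$ and all $p\in\cP$. Implied constants below may depend on these choices.

Let $K$ be large, and let $j$ be large in terms of $K$. Call a pair $n<n'$ \emph{discordant} if $n'-n\in\{m,2m,\ldots,Km\}$ and $f(n)\ne f(n')$. The interval $I_j$ contains at most $2\delta K|I_j|$ discordant pairs, and at least $|I_j|/(2Km)$ disjoint intervals of length $Km$. One of these intervals contains at most $4\delta K^2m$ discordant pairs. Within it, some class $b_i\bmod m$ contains at most $4\delta K^2/\beta$ of them.

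Write the members of this class in this interval as $b_i+my$, where $y$ runs over a set $Y$ of $K$ consecutive positive integers. Suppose that $f$ takes its less frequent value $w$ times on them. Then there are $w(K-w)\ge wK/2$ discordant pairs, so $w\le8\delta K/\beta$.

Let $\omega(y)$ count the primes in $\cP$ that divide $y$. Then
\[
\sum_{y\in Y}\omega(y)=\sigma K+O(1),\qquad
\sum_{y\in Y}\omega(y)^2\le2\sigma^2K+O(1),
\]
and
\[
\Big|\sum_{y\in Y}\omega(y)f(b_i+my)\Big|\le2\sum_{p\in\cP}\Delta(b_i,mp)=O(1).
\]
The more frequent value of $f$ has absolute value at least $v$, and the other value differs from it by $1$. By Cauchy--Schwarz on the $w$ exceptional terms,
\[
v\sigma K\le\big(w(2\sigma^2K+O(1))\big)^{1/2}+O(1).
\]
Letting $K\to\infty$ gives $v^2\le16\delta/\beta$, a contradiction.
\end{proof}

The second obstruction is a form of the classical fact that a set of density $\alpha$ with bounded discrepancy produces the eigenvalue $e(\alpha)$; see~\cite{FKS,Petersen}.

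\begin{lemma}\label{lem:irr}
If $f$ is nearly periodic along some sequence of intervals, and $\Delta(a,d)$ is finite for some $a$ and $d$, then $\alpha$ is rational.
\end{lemma}

\begin{proof}
Let $F(n)$ be the sum of $f(i)$ over $a<i\le n$ with $i\equiv a\pmod d$. This is a bounded sequence. After passing to a subsequence of the intervals, the limits $\lim_j\E_{n\in I_j}F(n+h)F(n)$ exist for all $h\in\Z$. They form a positive definite sequence, so by Herglotz's theorem they equal $\int e(h\theta)\,d\nu$ for a finite positive measure $\nu$ on $\T$. The corresponding measure for $F'(n)=F(n)-F(n-1)$ is $d\mu=|e(\theta)-1|^2d\nu$.

Given $\delta$, take $m$ as in \eqref{eq:np}. For $n>a$ and $h=kmd$ we have
\[
|F'(n+h)-F'(n)|\le|f(n+h)-f(n)|\in\{0,1\}.
\]
Hence $\int|e(kmd\theta)-1|^2d\mu\le\delta$ for every $k$. Averaging over $k$ gives $2\mu(\{\theta:md\theta\ne0\})\le\delta$. As $\delta$ is arbitrary, $\mu$ gives no mass to the irrationals, and so neither does $\nu$.

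We can therefore choose $m'\in\N$ with $\nu(\{\theta:m'd\theta\ne0\})<1/64$. For every $k$,
\[
\lim_j\E_{n\in I_j}|F(n+km'd)-F(n)|^2=\int|e(km'd\theta)-1|^2\,d\nu<\frac1{16}.
\]
On the other hand, $F(n+km'd)-F(n)\equiv-km'\alpha\pmod1$ for $n\ge a$. Thus $\|km'\alpha\|<1/4$ for every $k$, and $\alpha$ is rational.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:irr} and~\ref{thm:kakeya}]
Let $(\psi,\gamma)$ be admissible. Suppose that $\alpha$ is irrational or that $G$ has positive upper density. By Lemmas~\ref{lem:key}, \ref{lem:G} and~\ref{lem:irr}, for every $a$ there are infinitely many primes $p$ with $\Delta(a,p)>\kappa(p)$. If instead $G$ has density zero, note that every $a\notin G$ has $\Delta(a,d)=\infty$ for infinitely many $d$. With the pair from Lemma~\ref{lem:kakeya}, these statements give Theorems~\ref{thm:main} and~\ref{thm:irr}.

Now suppose that (B) fails for some $\rho,\eps$ and infinitely many $N$. Put $\gamma=\min(\rho,\eps,1)/5$, $M=\lfloor N/2\rfloor$ and $H=\lceil M^\gamma\rceil$. For large $N$ we have $H\le N^\rho$ and $N^{1-\eps}\le M/H^4$, so the counterexamples are $(M,H)$-Kakeya sets. Hence $(\log x,\gamma)$ is admissible, and Theorem~\ref{thm:kakeya} follows with $c'=\gamma/500$.
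\end{proof}

\section{Forcing Near Periodicity}\label{sec:key}

We prove Lemma~\ref{lem:key} in two steps. First we use a Kakeya set to find an interval on which the Fourier transform of $f$ is concentrated near rationals with fairly large denominators. Then we reduce the denominators repeatedly, on the same interval, until they are bounded.

Fix $f,a,\psi,\gamma$ as in that lemma. In this section ``large'' means large in terms of these data only. Let $\cK$ be an $(M,H)$-Kakeya set with $M$ large and $H\ge\exp(\gamma\psi(M))$. Put
\[
T=M^{63},\qquad N=MT,\qquad L=HT,\qquad\eta=M^{-58}.
\]
Let $\fM(Q)$ be the set of $\theta\in\T$ within distance $\eta$ of a rational with denominator at most $Q$.

\begin{lemma}\label{lem:top}
There is an interval $I$ of $L$ integers, all greater than $\max(a,M)$, such that $u=f\mathbf 1_I$ satisfies
\[
\int_{\T\setminus\fM(M^7)}|\hat u|^2\le\frac{40\,\kappa(2N)^2}{H}\,L .
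\]
\end{lemma}

\begin{proof}
Let $U=\{sT+y:s\in\cK,\ 1\le y\le L\}$, so that $|U|\le|\cK|L\le N/H^3$. Let $\cP$ be the set of primes in $(N,2N]$. Write each $p\in\cP$ as $p=dT+t$ with $M\le d<2M$ and $1\le t\le T$. For an integer $x\in(-L,L]$ define the \emph{line}
\[
\ell(p,x)=\{b_dT+x+kp:\ 1\le k\le H,\ 1\le x+kt\le L\}.
\]
The allowed values of $k$ form an interval, so a line is a progression with difference $p$ and at most $H$ terms. It is contained in $U$, because
\[
b_dT+x+kp=(b_d+kd)T+(x+kt).
\]

Put $D=2\kappa(2N)$. A line is \emph{bad} for a coloring $\phi:U\to\{-\alpha,1-\alpha\}$ if the sum of $\phi$ over it exceeds $D$ in absolute value. Let $\beta(\phi)$ be the proportion of pairs $(p,x)$ for which $\ell(p,x)$ is bad. Choose $x_p\in(-L,L]$ uniformly and independently for each $p\in\cP$. If $\beta(\phi)\ge H^{-2}$, the probability that none of the lines $\ell(p,x_p)$ is bad for $\phi$ is at most
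\[
\exp(-|\cP|/H^2)\le\exp(-|U|),
\]
since $H\ge2\log N$. There are $2^{|U|}$ colorings. So we can fix the $x_p$ in such a way that every coloring with no bad line among the $\ell(p,x_p)$ has $\beta(\phi)<H^{-2}$.

By the Chinese remainder theorem there is an integer $X$ with
\[
X+b_dT+x_p\equiv a\pmod p\qquad\text{for all }p=dT+t\in\cP,
\]
and with all elements of $X+U$ greater than $\max(a,M)$. Each set $X+\ell(p,x_p)$ is then a segment of $(a,p)$. Thus none of the chosen lines is bad for $\phi(n)=f(X+n)$, and $\beta(\phi)<H^{-2}$. Every line sum is at most $H$ in absolute value, so
\[
\E_{p\in\cP}\E_{x\in(-L,L]}\Big|\sum_{n\in\ell(p,x)}\phi(n)\Big|^2\le D^2+1 .
\]

Let $\cP_d$ be the set of primes in $(dT,(d+1)T]$. The sets $\cP_d$ with fewer than $T/(4\log N)$ elements together contain at most half of $\cP$. Hence there is a $d$ with $|\cP_d|\ge T/(4\log N)$ for which the same average over $\cP_d$ is at most $2(D^2+1)$. For this $d$, define
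\[
u_k(y)=f\big(X+(b_d+kd)T+y\big)\quad(1\le y\le L),
\]
and $u_k(y)=0$ for other $y$. The sum over $\ell(p,x)$ equals $\sum_ku_k(x+kt)$, and this expression vanishes for $x\notin(-L,L]$. By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int_\T\E_{p\in\cP_d}\Big|\sum_{k=1}^H\hat u_k(\theta)e(kt\theta)\Big|^2d\theta\le4L(D^2+1),
\qquad t=p-dT.
\end{equation}

Suppose that $|\E_{p\in\cP_d}e(jt\theta)|>1/(2H)$ for some $1\le j<H$. Then
\[
\Big|\sum_{p\in\cP_d}e(pj\theta)\Big|\ge\frac{T}{8H\log N}\ge\frac{2N}{M^2}.
\]
Lemma~\ref{lem:vin}, with $x=2N$ and $V=M^2$, gives $q\le M^6$ with $\|qj\theta\|\le\eta$. So $\theta\in\fM(M^7)$. For all other $\theta$ we may apply \eqref{eq:gram}, and \eqref{eq:planch} yields
\[
\sum_{k=1}^H\int_{\T\setminus\fM(M^7)}|\hat u_k|^2\le8L(D^2+1)\le40\,\kappa(2N)^2L .
\]
Choose $k$ for which the integral is smallest. The function $u_k$ is a translate of $f\mathbf 1_I$ for an interval $I\subseteq X+U$, and translation does not change $|\hat u_k|$.
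\end{proof}

Fix $I$ and $u$ as in Lemma~\ref{lem:top}, and define the nonincreasing function
\[
\eps(Q)=\frac1L\int_{\T\setminus\fM(Q)}|\hat u|^2 .
\]
The second step needs no Kakeya set. If $\hat g$ is supported on $\fM(Q)$, then a single residue class modulo a suitable prime already determines the norm of $g$.

\begin{lemma}\label{lem:descent}
Let $Q\le M^7$ be a large integer, and let $h$ be an integer with $(\log Q)^6\le h\le Q^{1/7}$. Then
\[
\eps(h^7)\le\frac{32\,\kappa(2Q^3)^2}{h}+61\,h(\log Q)\,\eps(Q).
\]
\end{lemma}

\begin{proof}
Put $R=Q^3$, and now let $\cP$ be the set of primes in $(R,2R]$. For $p\in\cP$ define operators on $\ell^2(\Z)$ by
\[
B_pv(n)=\sum_{k=1}^hv(n+kp),\qquad
W_pv(n)=p\,\mathbf 1_{n\equiv a\ (\mathrm{mod}\ p)}\,v(n).
\]
The operator $B_p$ has norm at most $h$, and $W_p$ commutes with $B_p$ and $B_p^*$. Therefore
\[
\cT=\E_{p\in\cP}B_p^*W_pB_p=\E_{p\in\cP}W_pB_p^*B_p
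\]
is positive semidefinite. For $n\equiv a\pmod p$, the value $B_pu(n)$ is the sum of $f$ over a segment of $(a,p)$, and it is nonzero for at most $L/p+h+1\le2L/p$ such $n$. Hence
\begin{equation}\label{eq:Tu}
\langle\cT u,u\rangle\le8L\,\kappa(2R)^2 .
\end{equation}

Suppose that $\hat v$ and $\hat v'$ are supported on $\fM(Q)$, and that $m=p$ or $m=pp'$ with distinct $p,p'\in\cP$. We claim that
\begin{equation}\label{eq:sample}
m\sum_{n\equiv a\ (\mathrm{mod}\ m)}v(n)\overline{v'(n)}=\langle v,v'\rangle .
\end{equation}
All prime factors of $m$ exceed $Q$. So for $0<b<m$, the distance in $\T$ from $b/m$ to a difference of two rationals with denominators at most $Q$ is at least
\[
1/(mQ^2)\ge1/(4Q^8)>2\eta .
\]
Thus $\fM(Q)$ and $\fM(Q)+b/m$ are disjoint, and $\sum_nv(n)\overline{v'(n)}e(bn/m)=0$. Expanding the congruence condition in additive characters proves \eqref{eq:sample}.

Define $g\in\ell^2(\Z)$ by $\hat g=\hat u\,\mathbf 1_{\fM(Q)}$, so that $\|u-g\|_2^2=L\eps(Q)$. Put $g_p=B_p^*B_pg$. The Fourier transforms of $B_pg$ and $g_p$ are also supported on $\fM(Q)$. By \eqref{eq:sample},
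\begin{equation}\label{eq:Z}
Z:=\langle\cT g,g\rangle=\E_p\|B_pg\|_2^2
=\int_{\fM(Q)}|\hat u(\theta)|^2\,\E_p\Big|\sum_{k=1}^he(kp\theta)\Big|^2d\theta .
\end{equation}
The same identity gives $\|W_pg_p\|_2^2=p\|g_p\|_2^2$, and $\langle W_pg_p,W_{p'}g_{p'}\rangle=\langle g_p,g_{p'}\rangle$ for $p\ne p'$. Consequently
\[
\|\cT g\|_2^2\le\Big(1+\frac{2R}{|\cP|}\Big)\E_p\|g_p\|_2^2\le15\,h^2(\log Q)Z .
\]
By Cauchy--Schwarz, for the form defined by $\cT$ and for the usual inner product,
\[
Z=\langle\cT u,g\rangle-\langle u-g,\cT g\rangle
\le\langle\cT u,u\rangle^{1/2}Z^{1/2}+\|u-g\|_2\,\|\cT g\|_2 .
\]
Together with \eqref{eq:Tu}, this gives
\begin{equation}\label{eq:Zupper}
Z\le16L\,\kappa(2R)^2+30\,h^2(\log Q)L\,\eps(Q).
\end{equation}

It remains to bound $Z$ from below. Suppose that $\theta\in\fM(Q)$ and $|\E_pe(jp\theta)|>1/(2h)$ for some $1\le j<h$. Then
\[
\Big|\sum_{p\in\cP}e(pj\theta)\Big|\ge\frac{R}{4h\log R}\ge\frac{2R}{h^2}.
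\]
By Lemma~\ref{lem:vin}, with $x=2R$ and $V=h^2$, the point $\theta$ is within $h^6/(2R)<Q^{-2}/2$ of a rational with denominator at most $h^7\le Q$. It is also within $\eta<Q^{-2}/2$ of a rational with denominator at most $Q$. These two rationals are less than $Q^{-2}$ apart, so they are equal, and $\theta\in\fM(h^7)$.

Hence \eqref{eq:gram}, with $h$ in place of $H$, applies throughout $\fM(Q)\setminus\fM(h^7)$. From \eqref{eq:Z} we get $Z\ge\frac12hL(\eps(h^7)-\eps(Q))$. Comparing this with \eqref{eq:Zupper} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Call an integer $Q\le M^7$ \emph{good} if $\eps(Q)\le\exp(-\gamma\psi(Q)/10)$. By Lemma~\ref{lem:top},
\[
\eps(M^7)\le\exp\big(-(1-\tfrac{128}{500}-o(1))\gamma\psi(M)\big).
\]
Since $1-\frac{128}{500}>\frac7{10}$ and $\psi(M^7)\le7\psi(M)$, the integer $M^7$ is good for large $M$.

Let $Q$ be large and good, and put $h=h(Q)=\lfloor\exp(\gamma\psi(Q)/20)\rfloor$. This $h$ satisfies the hypotheses of Lemma~\ref{lem:descent}, and $h^7<Q$. Moreover $\eps(Q)\le h^{-2}$, while $\kappa(2Q^3)^2=h^{6/25+o(1)}$ and $\log Q=h^{o(1)}$ as $Q\to\infty$. Therefore
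\begin{equation}\label{eq:step}
\eps(h^7)\le h^{-3/4}\le\exp(-\gamma\psi(h^7)/10),
\end{equation}
where the last step uses $\gamma\psi(h^7)\le7\log h$. So $h^7$ is good as well. The size of $Q$ required for this does not depend on $M$.

Now let $Q_*\le M^7$ be a large integer. Starting from $M^7$, replace $Q$ by $h(Q)^7$ until the result is below $Q_*$. Apply \eqref{eq:step} to the last value $Q\ge Q_*$. As $\eps$ is nonincreasing and $h$ is nondecreasing,
\[
\eps(Q_*)\le\eps(h(Q)^7)\le h(Q_*)^{-3/4}.
\]
This bound is uniform in $M$.

Given $\delta>0$, choose a large $Q_*$ with $4h(Q_*)^{-3/4}\le\delta$, and put $m=Q_*!$. On $\fM(Q_*)$ we have $|e(km\theta)-1|\le2\pi km\eta$. For all large $M$ and every $k$, Plancherel's theorem gives
\[
\sum_n|u(n+km)-u(n)|^2\le\big(\delta+(2\pi km\eta)^2\big)L .
\]
Apart from the last $km$ elements of $I$, each $n\in I$ with $f(n+km)\ne f(n)$ contributes $1$ to the left side. Let $M$ tend to infinity through the values supplied by admissibility. Then $\eta\to0$ and $L\to\infty$. The intervals $I$ were chosen independently of $\delta$ and $k$, so they satisfy \eqref{eq:np}.
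\end{proof}

\section{Conclusion}

We have shown that in Problem~\ref{prob}, the progressions with any one starting point already have discrepancy at least $d^{c/\log\log d}$ infinitely often. This rate is determined by the size of the Kakeya sets in Lemma~\ref{lem:kakeya}, and Theorem~\ref{thm:kakeya} shows that polynomially smaller sets would give a power of $d$. We have not optimized $c$.

Two questions remain. The first is whether the exceptional set in Theorem~\ref{thm:main}(2) is always empty. Our argument does not exclude an exception at $a=0$ for a sequence whose sums are unbounded along many other progressions, although by Lemma~\ref{lem:key} such a sequence must be nearly periodic along suitable intervals. The second is whether the arithmetic Kakeya conjecture, conversely, yields a $\pm1$ sequence with $\Delta_f(a,d)\le d^{o(1)}$ for each $a$.

\end{document}
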